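\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{rem}[thm]{Remarks}
\newtheorem{example}[thm]{Example}

\newcommand{\si}{\sigma}
\newcommand{\acl}{{\rm acl}}
\newcommand{\trdeg}{{\rm tr.deg}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\pH}{{}^{p}\!H}
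\newcommand{\ptau}{{}^{p}\tau}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1}.}

\title{On modular sets defined by difference equations\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $\phi$ be a dominant endomorphism of a connected commutative algebraic group $G$ in characteristic $p>0$. The case to keep in mind is $G={\mathbb G}_a^n$, with $\phi$ given by a matrix of additive polynomials. Assume that the equation $\si(x)=\phi(x)$ is modular, that is, does not interact with any of the fixed fields $\si^k(x)=x^{p^m}$. We describe the finite equivariant covers of the dynamics $(G,\phi)$. Every separable one is \'etale, and is dominated by an isogeny followed by an Artin--Schreier--Witt cover of {\em quadratic} type, such as $z^p-z=xy$ (\ref{dyn}, and more generally \ref{covers}). Classes of higher degree never occur, and neither does non-solvable monodromy.

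In model-theoretic terms, this determines the full induced structure on all modular subgroups of algebraic groups in the theory ACFA of existentially closed difference fields. We prove (Theorem \ref{qe}):
\begin{quote}
{\em Every definable subset of a modular group is a finite Boolean combination of quadrics.}
\end{quote}
A quadric is a level set of a definable quadratic map from a coset of a definable subgroup to a finite abelian $p$-group.

In characteristic $0$, modular types are stable \cite{CH}, so that cosets suffice by the theorem of Hrushovski and Pillay \cite{HP}. In characteristic $p$, Chatzidakis, Hrushovski and Peterzil \cite{CHP} showed that cosets suffice for quantifier-free formulas. Chatzidakis and Hrushovski \cite{CH2} extended this to all formulas for subgroups of semi-abelian varieties. For additive groups the statement with cosets is false \cite{CH}, and to our knowledge no description of the definable sets was available. The geometry that emerges is that of the bilinear and quadratic spaces of Cherlin and Hrushovski \cite{ChH}. The semi-abelian case is recovered along the way, with a different proof.

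The theorem on groups comes from a result about arbitrary modular types. Let $K$ and $F$ be algebraically closed difference fields, independent over an algebraically closed difference field $E$. The ways of amalgamating $K$ and $F$ are governed by the finite $\si$-stable extensions of $KF$. Theorem \ref{bilinear} classifies these when $F$ is modular over $E$ and $K$ is arbitrary. They are abelian $p$-extensions, and their characters are bilinear forms $\sum a_ib_i$ in Witt vectors $a_i$ over $K$ and $b_i$ over $F$ which satisfy additive difference equations. It follows that the independence theorem holds with uniqueness for modular types (\ref{unique}). The dichotomy between modular sets and fields then turns out to be a combinatorial dividing line: a definable set is modular if and only if it is $2$-dependent (Theorem \ref{fop}).

The invariants used in \cite{CH2} come from the value groups of valuations on a torus. Ours is cohomological. View a cover of $KF$ as a family of local systems $\cF_y$ on a variety $U$, with parameter $y$ in a variety $V$, and consider the complex $R\Gamma_c(U,\cF_y\otimes\cF_{y'}^\vee)$ on $V\times V$. On the diagonal it has a class of top degree. The theory of weights singles out a perverse sheaf carrying this class. Its singularities through the diagonal do not depend on the choice of $U$, and are therefore preserved by $\si$. Modularity forces this sheaf to be smooth on its support near the diagonal. Artin's vanishing theorem then shows that the family has at most $\dim U$ moduli (\ref{dimension}). The same bound applies to tensor products of many independent members of the family, and this is possible only for characters.

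Detecting isomorphic local systems by top-degree cohomology is a familiar device in the study of exponential sums \cite{Ka}. The use of degree growth to exclude invariant ramification divisors is taken from \cite{CH} and \cite[3.12]{CH2}. Quadratic sheaves on unipotent groups are studied, for other purposes, in \cite{Ta}.

Section 1 fixes notation and recalls what we need about ACFA. Section 2 introduces bilinear classes, quadratic covers and quadrics. Section 3 proves the bound on moduli. The main theorems and their consequences are in Section 4.

\section{Notation and preliminary results}

\begin{para}{\bf Conventions}.
We work in a large saturated model $(\Omega,\si)$ of ACFA of characteristic $p>0$. The reduct $\Omega[k]=(\Omega,\si^k)$ is also a saturated model of ACFA. Difference fields are inversive, and $E$ always denotes a small algebraically closed difference subfield. We write $E(a)_\si$ for the difference field generated by $a$ over $E$, and $\acl(Ea)$ for its algebraic closure. Independence of algebraically closed difference fields is linear disjointness, and the theory is supersimple. For these facts see \cite[\S1]{CH}.

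{\bf Varieties, algebraic groups and function fields are replaced by their perfections.} This changes neither the $\Omega$-points nor the \'etale topology. Thus ``smooth'' means the perfection of a smooth variety, and ``finitely generated'', ``regular ring'' and ``noetherian'' are understood in the same way. Isogenies are then \'etale. Varieties are irreducible.
\end{para}

\begin{para}\label{babbitt}{\bf Completions of quantifier-free types}.
A finite extension $L$ of a perfect difference field $A\subset\Omega$ is {\em $\si$-stable} if $\si(L)=L$. The Galois closure of such an extension is again $\si$-stable. For Galois $L$ the condition does not depend on how $\si$ is extended to $A^{alg}$. If $L$ is $\si^k$-stable, then $L\si(L)\cdots\si^{k-1}(L)$ is $\si$-stable.

We use Babbitt's theorem (\cite[7.VIII]{Co}, \cite[1.4]{CH2}) in the following form. An $E$-embedding of difference fields $A\to\Omega$ is elementary if and only if it extends to an embedding of difference fields $L\to\Omega$ for each finite $\si$-stable Galois extension $L$ of $A$.
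\end{para}

\begin{para}\label{modular}{\bf Modularity}.
An $E$-invariant set $S$ is {\em modular} if every tuple $a$ from $S$ is independent from every $A=\acl(A)\supseteq E$ over $\acl(Ea)\cap A$. A type is modular if its set of realisations is. We say that a field $F$ is {\em modular over $E$} if $F=\acl(Eb)$ for a finite tuple $b$ with $tp(b/E)$ modular. The following facts will be used; see also \cite[1.6 and 3.12]{CH2}.
\begin{enumerate}
\item[(M1)] \cite[(7.5)]{CHP} $S$ is modular if and only if every type realised in $S$ over an algebraically closed set containing $E$ is orthogonal to all the fixed fields $\si^k(x)=x^{p^m}$, $k\geq1$, $m\in\Z$. Modularity is preserved under enlarging the base, forming finite tuples, taking algebraic closure, and passing to $\Omega[k]$. A modular field has finite transcendence degree over $E$.
\item[(M2)] \cite[(4.5)]{CH} If $tp(c/E)$ is modular and $\trdeg(\acl(Ec)/E)=1$, then the separable degrees $[E(c,\si^jc):E(c)]_s$, $j\in\Z$, are unbounded.
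\end{enumerate}
\end{para}

\begin{para}\label{fod}{\bf Fields of definition}.
Let $K$ and $F$ be algebraically closed fields, linearly disjoint over $E$. The ring $K\otimes_EF$ is a normal domain, and its fraction field $KF$ is perfect. Keeping $K$ fixed, write $\Pi(F)$ for the absolute Galois group of $KF$.

If $C$ is algebraically closed and $E\subseteq C\subseteq F$, then $KF$ is regular over $KC$, so $\Pi(F)\to\Pi(C)$ is onto. A finite quotient or a representation of $\Pi(F)$, or the corresponding Galois extension, is {\em defined over $C$} if it factors through $\Pi(C)$. This is unaffected by enlarging $F$. Since $\Pi(E)=1$, only trivial objects are defined over $E$. We use the same terminology with $K$ and $F$ exchanged.
\end{para}

\begin{lem}\label{descent}
Let $C\subseteq C_1,C_2\subseteq F$ be algebraically closed fields containing $E$, with $C_1$ and $C_2$ independent over $C$. A finite Galois extension $L$ of $KF$ which is defined over $C_1$ and over $C_2$ is defined over $C$.
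\end{lem}

\begin{proof}
Write $L=KF(\alpha_1)=KF(\alpha_2)$ with $\alpha_i$ algebraic over $KC_i$. Let $P_i\in KC_i[T]$ be the minimal polynomial of $\alpha_i$, and write $\alpha_1=R(\alpha_2)$ with $R\in KF[T]$. Then $P_2$ divides $P_1\circ R$.

Choose finitely generated algebras $C\subseteq A_2\subseteq C_2$ and $C_1\otimes_CA_2\subseteq A\subseteq F$ with the following properties. The coefficients of $P_2$ are fractions of elements of $K\otimes A_2$, those of $R$ are fractions of elements of $K\otimes A$, and a single non-zero $h\in K\otimes A$ is a multiple of all the denominators.

The $C$-points of $\Spec\,A_2$ are dense in $\Spec(C_1\otimes_CA_2)$, and $\Spec\,A$ dominates this scheme. Hence the $C_1$-homomorphisms $\theta:A\to C_1$ with $\theta(A_2)\subseteq C$ are Zariski dense. Choose one with $(1\otimes\theta)h\neq0$. If $\beta$ is a root of $P_2^\theta\in KC[T]$, then $R^\theta(\beta)$ is a root of $P_1$. As $L$ is Galois, $L\subseteq(KC)^{alg}F$.
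\end{proof}

\begin{lem}\label{kernel}
Let $X,Y$ be smooth varieties over $E$, and let $K,F$ be independent algebraic closures of $E(X),E(Y)$. The image of the absolute Galois group of $KF$ in $\pi_1(X\times Y)$ is the kernel $J$ of $\pi_1(X\times Y)\to\pi_1(X)\times\pi_1(Y)$.
\end{lem}

\begin{proof}
The image is a closed normal subgroup contained in $J$. Conversely, consider a Galois \'etale cover of $X\times Y$ whose function field lies in $KF$. It is given by a homomorphism $(h_1,h_2)$ on
$$\Gal(KF/E(X\times Y))=\Gal(K/E(X))\times\Gal(F/E(Y)).$$
Its restriction to $X_F$ is \'etale and comes from $h_1$ by base change. So $h_1$ factors through $\pi_1(X)$. Likewise $h_2$ factors through $\pi_1(Y)$, and $J$ acts trivially on the cover.
\end{proof}

\section{Definable groups, bilinear classes and quadrics}

\begin{para}\label{groups}{\bf Setting}.
Algebraic groups are commutative and defined over $E$; see \ref{remarks} for the general case. We recall some facts from \cite[2.1]{CH2}. The $\si$-topology is noetherian. A definable subgroup has finite index in its $\si$-closure.

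Let $B$ be an irreducible $\si$-closed subgroup of finite rank, defined over $E$. A {\em generic} of $B$ is an element $a$ whose $\si$-locus over $E$ is $B$. Let $B_{(m)}$ be the algebraic locus of $(\si^{-m}a,\dots,\si^ma)$ over $E$. It is a connected algebraic group, and for large $m$ the projections $B_{(m+1)}\to B_{(m)}$ are isogenies. Put $\bG=\varprojlim B_{(m)}$. Then $E(\bG)$ is the perfect hull of $E(a)_\si$. The shift is an isomorphism $s:\bG\to\bG^\si$, and we identify $B$ with $\{x\in\bG(\Omega)\mid\si(x)=s(x)\}$.
\end{para}

The next lemma is the usual stabiliser argument for one-based groups \cite{HP}.

\begin{lem}\label{coset}
Let $G$ be an algebraic group and $g\in G(\Omega)$. Assume that $tp(g/E)$ is modular, and that $g$ lies in an $E$-definable coset of a definable subgroup of finite rank. Then for any $A=\acl(A)\supseteq E$, the algebraic locus $X$ of $g$ over $A$ is a coset of a connected algebraic subgroup defined over $E$.
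\end{lem}

\begin{proof}
The sums of finitely many independent realisations of $tp(g/E)$ have bounded SU-rank. Take such a sum $b$ of maximal rank, with its summands independent from $Ag$, and let $c=b+g$. Then $\SU(c/Ag)=\SU(b/E)\geq\SU(c/E)$, so $c$ is independent from $Ag$ over $E$.

The locus of $c$ over $\acl(Ab)$ is $X+b$. By modularity it is defined over $\acl(Ec)$. Hence $Y=X-g=(X+b)-c$ is defined over both $\acl(Ag)$ and $\acl(Ec)$, and so over $E$. It follows that $X=Y+g'$ for every generic point $g'$ of $X$ over $A$. Thus differences of generic points of $X$ stabilise $Y$. Since $0\in Y$, the variety $Y$ equals its stabiliser.
\end{proof}

\begin{para}\label{witt}{\bf Witt vectors}.
Fix $r\geq1$. Let $W_r$ be the ring of Witt vectors of length $r$, with Frobenius $\Fr$. For a perfect ring $R$, Artin--Schreier--Witt theory gives
$$H^1(\Spec\,R,\Z/p^r)=W_r(R)/(\Fr-1)W_r(R).$$
Let $U=W_{r_1}\times\dots\times W_{r_t}$ with $r_i\leq r$. For $a,b\in U(R)$, we denote by $[a,b]$ the class of $\sum p^{r-r_i}a_ib_i$. It is additive in $a$ and in $b$. An element of $U(\Omega)$ is called {\em additive over $E$} if it lies in an $E$-definable coset of a definable subgroup of $U(\Omega)$ of finite rank.

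Let $\cD=W_r(E)[\Fr,\Fr^{-1}]$ be the twisted Laurent polynomial ring. It has an anti-involution which fixes $W_r(E)$ and inverts $\Fr$. If $f\notin p\cD$, then $\cD/\cD f$ has finite length over $W_r(E)$, so each of its elements is killed by a monic polynomial in $\Fr$. Hence $\cD\setminus p\cD$ is an Ore set, on both sides. Let $D$ be the localisation. It is a local ring with maximal ideal $pD$, so every matrix over $D$ is equivalent to a diagonal matrix whose entries are powers of $p$.

For algebraically closed $F\supseteq E$, put $M(F)=W_r(F)/W_r(E)$. A non-zero additive polynomial over $E$ acts bijectively on $F/E$. Filtering by powers of $p$, we see that $M(F)$ is a left $D$-module. It is flat over $\Z/p^r$, so any lift of a basis of $M(F)/p$ is a $D$-basis of $M(F)$. Through the anti-involution it is also a free right $D$-module.
\end{para}

\begin{lem}\label{tensor}
Let $K,F$ be algebraically closed difference fields, independent over $E$.
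\begin{enumerate}
\item $H^1(\Spec(K\otimes_EF),\Z/p^r)=M(K)\otimes_DM(F)$.
\item If a class $\chi$ in this group is fixed by some $\si^k$, $k\geq1$, then $\chi=[a,b]$ for some $U$ as above and some $a\in U(K)$, $b\in U(F)$ which are additive over $E$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $W_r(K\otimes_EF)=W_r(K)\otimes_{W_r(E)}W_r(F)$, since both sides are flat over $\Z/p^r$ and agree modulo $p$. The Frobenius coinvariants of this ring are $W_r(K)\otimes_\cD W_r(F)$. Now $W_r(E)\otimes_\cD W_r(F)=W_r(F)/(\Fr-1)=0$, and similarly on the other side. So the coinvariants are $M(K)\otimes_\cD M(F)=M(K)\otimes_DM(F)$.

(2) By diagonalising, write $\chi=\sum p^{r-r_i}a_i\otimes b_i$, where $(a_i)$ and $(b_i)$ are parts of bases. Lift the $a_i$ and $b_i$ to Witt vectors and reduce them modulo $p^{r_i}$. This gives $a\in U(K)$ and $b\in U(F)$ with $\chi=[a,b]$.

The contractions of $\chi$ with the linear forms on $M(K)$ form the submodule of $M(F)$ generated by the $b_i'=p^{r-r_i}b_i$. This submodule depends only on $\chi$, so it is $\si^k$-stable. Clearing denominators gives equations
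$$f_i(\si^kb_i')=\sum_jd_{ij}(b_j')+e_i,\qquad f_i\in\cD\setminus p\cD,\quad d_{ij}\in\cD,\quad e_i\in W_r(E).$$
The associated homogeneous system defines a subgroup of $U(\Omega)$ on which $\si^k(x)$ is algebraic over $E(x)$. This subgroup has finite rank, so $b$ is additive. The argument for $a$ is symmetric.
\end{proof}

\begin{para}\label{quadrics}{\bf Quadratic covers and quadrics}.
Let $G$ be a connected algebraic group, $N$ a finite abelian group, and $\chi\in H^1(G,N)$. Writing pull-backs as substitutions, put
$$\partial\chi(x,y)=\chi(x+y)-\chi(x)-\chi(y)\in H^1(G\times G,N).$$
If $\partial\chi=0$ and the torsor is connected, then the group law lifts to the torsor and makes it an isogeny onto $G$. We call $\chi$ {\em quadratic} if
$$\partial\chi(x+x',y)=\partial\chi(x,y)+\partial\chi(x',y)\quad\hbox{on }G^3.$$
A {\em quadratic cover} of $G$ is a composite $P\to G'\to G$, where $G'\to G$ is an isogeny and $P\to G'$ is a connected torsor under a finite abelian $p$-group, with quadratic class. A quadratic cover of the group $\bG$ of \ref{groups} is a connected cover pulled back from a quadratic cover of some $B_{(m)}$.

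Let $H$ be a coset of a definable subgroup $H_0$ of $G(\Omega)$, and let $N$ be a finite abelian $p$-group. A definable map $q:H\to N$ is {\em quadratic} if
$$\sum_{\epsilon\in\{0,1\}^3}(-1)^{\epsilon_1+\epsilon_2+\epsilon_3}\,q(x+\epsilon_1h_1+\epsilon_2h_2+\epsilon_3h_3)=0$$
for all $x\in H$ and $h_i\in H_0$. A {\em quadric} is a set $\{x\in H\mid q(x)=c\}$. In particular, cosets are quadrics.
\end{para}

\begin{lem}\label{image}
Let $q:H\to N$ be quadratic, and let $\pi$ be a homomorphism of algebraic groups with finite fibres on $H$. Then $\pi(\{q=c\})$ is a finite union of quadrics. They are defined over any model over which $q$ and $\pi$ are defined.
\end{lem}

\begin{proof}
After translating, assume that $H$ is a group. The map $\beta(x,y)=q(x+y)-q(x)-q(y)+q(0)$ is bi-additive. Let $C=H\cap\ker\pi$. The subgroup $H'=\{x\in H\mid\beta(x,C)=0\}$ has finite index in $H$. Fix a coset $x_0+H'$. For $x$ in this coset and $k\in C\cap H'$,
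$$q(x+k)-q(x)=q(k)-q(0)+\beta(x_0,k).$$
The right side is a homomorphism $\lambda:C\cap H'\to N$, independent of $x$. So $q$ induces a quadratic map $\pi(x_0+H')\to N/{\rm im}\,\lambda$. The image of $\{q=c\}\cap(x_0+H')$ is the level set of $c+{\rm im}\,\lambda$.
\end{proof}

\begin{example}\label{example}
Quadrics cannot be dispensed with. The following example is in the spirit of \cite[\S6]{CH}, and imitates the pairing between the kernels of an additive polynomial and of its adjoint \cite{Po}. Let
$$B=\{x\mid\si(x)=x^p+x\},\qquad B^*=\{y\mid\si(y)^{1/p}+\si(y)=y\}.$$
Both groups have transcendence degree $1$ and unbounded separable degrees. So they are orthogonal to the fixed fields, and are modular. For $(x,y)\in B\times B^*$ choose $z$ with $z^p-z=xy$, and put
$$\beta(x,y)=\si(z)-z-x\,\si(y)^{1/p}.$$
A direct computation shows that $\beta$ is a bi-additive map to $\Fp$.

Let $x,y$ be independent generics over a model $E$. By \ref{tensor}(1), $z\notin\acl(Ex)\acl(Ey)$, so $\si(z)$ may be altered by any element of $\Fp$. Thus $\beta(x,y)$ is not determined by the types of $x$ and of $y$. Membership of $(x,y)$ in an $E$-definable coset is so determined. Hence $\{\beta=0\}$ is not a Boolean combination of cosets.
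\end{example}

\section{Technical lemmas}

Fix a prime $\ell\neq p$. Sheaves have coefficients in $\Ql$.

\begin{para}\label{weights}{\bf Weights}.
Let $S$ be a variety over $E$. By a {\em mixed complex} on $S$ we mean a mixed complex on a model of $S$ over a finitely generated subring $\Lambda$ of $E$, taken up to enlarging $\Lambda$ (compare \cite[\S6]{BBD}, \cite{Mo}). The models are of finite type over $\Fp$, and the transition maps may be taken smooth. So the results of \cite{De} and \cite[\S5]{BBD} apply. We shift perverse degrees by $\dim\Lambda$, so that they agree with those on $S$.

A complex $\cA$ has weight $\leq w$ if each $H^d(\cA)$ has weights $\leq d+w$. A local system given by a representation of the group of a finite Galois cover is canonically pure of weight $0$. We need the following facts.
\begin{enumerate}
\item[(W1)] If $\cA$ has weight $\leq0$, so do $R\pi_!\cA$ and the perverse truncations of $\cA$ (\cite[3.3.1]{De}, \cite[5.4.1]{BBD}).
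\item[(W2)] Mixed perverse sheaves have finite length and a functorial weight filtration, and each ${\rm gr}^W_j$ is exact \cite[5.3.5]{BBD}. Stalks at geometric points also have such filtrations, obtained by restricting to a dense open subset of the closure of the point.
\item[(W3)] A pure perverse sheaf becomes semisimple on $S$. Over $\overline{\mathbb F}_p$ this is \cite[5.3.8]{BBD}, and it passes to the geometric generic fibre by Clifford's theorem.
\item[(W4)] If $\pi:T\to S$ is affine, $T$ is smooth and $\cH$ is lisse on $T$, then $R\pi_!\cH$ lies in perverse degrees $\geq\dim T$ (Artin's theorem, \cite[4.1.2]{BBD}).
\end{enumerate}
All these notions are transported by isomorphisms of schemes lying over an automorphism of $E$.

For $\cA$ of weight $\leq0$ and a geometric point $s$, put
$$h^d_s(\cA)={\rm gr}^W_d\,H^d(\cA)_s,\qquad P^j(\cA)=\bigl({\rm gr}^W_j\,\pH^j\cA\bigr)[-j].$$
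Thus $P^j(\cA)$ is pure of weight $0$ and sits in perverse degree $j$. Let $\cA'\to\cA\to\cA''$ be a distinguished triangle of complexes of weight $\leq0$. The connecting maps start from objects of smaller weight, so the sequences
\begin{equation}\label{left}
0\to h^d_s(\cA')\to h^d_s(\cA)\to h^d_s(\cA''),\qquad 0\to P^j(\cA')\to P^j(\cA)\to P^j(\cA'')
\end{equation}
are exact. By (W3), the functor $h^d_s$ is exact on pure objects of weight $0$ in a fixed perverse degree.
\end{para}

\begin{lem}\label{symbol}
Let $\cK$ be a mixed complex of weight $\leq0$ on $S$, and let $0\neq t\in h^d_s(\cK)$.
\begin{enumerate}
\item The class $t$ determines an integer $j$ and a non-zero element $\bar t\in h^d_s(P^j(\cK))$. There is a smallest mixed subobject $Q(\cK,t)$ of $P^j(\cK)$ with $\bar t\in h^d_s(Q(\cK,t))$.
\item Let $\cK\to\cK'$ be a morphism such that $\cK'$ and the cone have weight $\leq0$, and let $t'$ be the image of $t$. Then $t'$ is non-zero and determines the same $j$, and $Q(\cK,t)$ maps isomorphically onto $Q(\cK',t')$.
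\item Suppose that a simple constituent of $P^j(\cK)$ on $S$ has support $Z$, with generic point $z$. Then $H^{j-\dim Z}(\cK)_z\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (\ref{left}), the spaces $h^d_s(\ptau_{\leq j}\cK)$ form an increasing filtration of $h^d_s(\cK)$, whose $j$-th quotient embeds in $h^d_s(\pH^j\cK[-j])$. This last space embeds in $h^d_s(P^j(\cK))$, because the kernel of $\pH^j\cK[-j]\to P^j(\cK)$ has weight $\leq-1$. Let $j$ be the first step of the filtration containing $t$, and let $\bar t$ be the image of $t$. An exact functor preserves intersections, and $P^j(\cK)$ has finite length. So the smallest subobject exists.

(2) By (\ref{left}), $P^j(\cK)\to P^j(\cK')$ is injective, and hence induces an injection on $h^d_s$. So $t'$ lies in step $j$ of the filtration, and its image in $h^d_s(P^j(\cK'))$ is the non-zero image of $\bar t$. The assertions follow.

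(3) Put $e=j-\dim Z$. A complex in perverse degrees $\leq j$ has no cohomology at $z$ in degree $e+1$. Therefore $H^e(\ptau_{\leq j}\cK)_z\to H^e(P^j(\cK))_z$ is onto. The generic stalk of the given constituent contributes a non-zero part of weight $e$ to the target. So $h^e_z(\ptau_{\leq j}\cK)\neq0$, and this space embeds in $h^e_z(\cK)$ by (\ref{left}).
\end{proof}

\begin{para}\label{construction}{\bf The sheaf attached to a representation}.
Let $K,F$ be as in \ref{fod}, with $m=\trdeg(F/E)$ finite. Let $\rho$ be an irreducible representation of $\Pi(F)$ with finite image. Choose smooth varieties $U$ and $V$ with $E(U)\subset K$ and $E(V)\subset F=E(V)^{alg}$, such that $\rho$ extends to a representation, with the same image, of the absolute Galois group of $E(U\times V)$. This extension defines a local system $\cF$ on a dense open subset of $U\times V$.

Put $n=\dim U$ and $S=V\times V$. Choose an open subset $T$ of $U\times S$ which contains the generic point of $U\times({\rm diagonal})$, and on which
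$$\cH={\rm pr}_{12}^*\cF\otimes{\rm pr}_{13}^*\cF^\vee$$
is lisse. Let $\pi:T\to S$ be the projection, and let $\cK=R\pi_!\cH$. This complex has weight $\leq0$.

As $V$ varies, $\Spec(F\otimes_EF)$ is the limit of the varieties $V\times V$ along \'etale maps. We write $z_V$ for the image in $S$ of a prime $z$ of $F\otimes_EF$, and $\kappa(z)$ for its residue field. Let $\delta$ be the kernel of the multiplication $F\otimes_EF\to F$. It gives a geometric generic point of the diagonal.

Every generisation of $\delta_V$ is of the form $z_V$ with $z\subseteq\delta$, by flatness. There are only finitely many such $z$ above a given point. Indeed, the local rings at $\delta$ and at $\delta_V$ have the same strict henselisation, which is noetherian.

The fibre $T_\delta$ is a dense open subset of $U_F$, on which $\cH={\rm End}(\cF)$. The scalar endomorphisms give a line
$$H^{2n}_c(T_\delta,\Ql)\subseteq H^{2n}(\cK)_\delta=h^{2n}_\delta(\cK).$$
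Let $t$ span this line, and let $Q_V$ be the semisimple perverse sheaf on $S$ underlying $Q(\cK,t)$. It has a constituent whose support contains $\delta_V$.

For a prime $z\subseteq\delta$, consider the sum of the constituents of $Q_V$ whose support is the closure of $z_V$. Its generic stalk gives, by restriction, a representation $\cL_{V,z}$ of the absolute Galois group of $\kappa(z)$.
\end{para}

\begin{lem}\label{canonical}
There are representations $\cL_z$, for $z\subseteq\delta$, with $\cL_{V,z}\simeq\cL_z$ for all $z$ as soon as $E(V)$ is large enough. The set $\cZ=\{z\mid\cL_z\neq0\}$ is finite. The set $\cZ$ and the isomorphism classes of the $\cL_z$ depend only on the isomorphism class of $\rho$.
\end{lem}

\begin{proof}
Replace $V$ by a variety $V'$ \'etale over it, and $T$ by its inverse image. Then $\cK$ and $t$ are replaced by their pull-backs. By minimality, $Q_{V'}$ is contained in the pull-back of $Q_V$, so that $\cL_{V',z}\subseteq\cL_{V,z}$. Only finitely many $\cL_{V,z}$ are non-zero, and they have finite dimension. Hence they stabilise.

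We next check that $Q_V$ is unchanged by each of the following operations.

(a) Shrinking $T$ to $T'$; this includes shrinking $U$. The cone of $R\pi_!(\cH|T')\to\cK$ is the direct image with compact support of $\cH|(T\setminus T')$, and has weight $\leq0$. The map preserves the line spanned by $t$, so \ref{symbol}(2) applies.

(b) Replacing $U$ by a connected finite \'etale cover, and $T$ by its inverse image. Pull-back makes $\cK$ a direct summand of the new complex and preserves the line spanned by $t$. Again \ref{symbol}(2) applies.

(c) Replacing $U$ and $T$ by $U\times{\mathbb A}^1$ and $T\times{\mathbb A}^1$. This replaces $\cK$ by $\cK(-1)[-2]$, and does not affect the underlying perverse sheaf $Q_V$.

A finitely generated extension of the perfect field $E(U)$ is finite separable over some $E(U\times{\mathbb A}^e)$. Moreover, any two extensions of $\rho$ as in \ref{construction} agree once $U$ and $V$ are large enough. So any two sets of choices can be brought to a common one by (a), (b), (c) and by enlarging $E(V)$.
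\end{proof}

From now on $F$ is a difference field which is modular over $E$, and $\si$ acts on $F\otimes_EF$ by $\si\otimes\si$. For an algebraically closed $C$ with $E\subseteq C\subseteq F$, let $z_C$ be the kernel of $F\otimes_EF\to F\otimes_CF$. The closure of $(z_C)_V$ has dimension $2m-\trdeg(C/E)$.

\begin{lem}\label{periodic}
If a prime $z\subseteq\delta$ is fixed by $\si^k$, then $z=z_C$ for some $\si^k$-stable algebraically closed subfield $C$ of $F$.
\end{lem}

\begin{proof}
The field $\kappa(z)$ is a $\si^k$-difference field generated by two copies $F$ and $\iota(F)$ of $F$. Embed it in $\Omega[k]$ over the first copy. By modularity in $\Omega[k]$, the two copies are linearly disjoint over $C=F\cap\iota(F)$. If $c=\iota(c')$, then $c\otimes1-1\otimes c'\in z\subseteq\delta$, and so $c=c'$. Thus $\iota$ is the identity on $C$, and $z=z_C$.
\end{proof}

\begin{lem}\label{smooth}
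Let $C$ be $\si^k$-stable, and let $z=z_C$. Assume that $E(V)$ contains a transcendence basis of $C$ over $E$, and let $Z$ be the closure of $z_V$. Let $\cL$ be a local system on a dense open subset of $Z$ whose pull-back to $\kappa(z)$ is isomorphic to its transform under $\si^k$. Then $Z$ is smooth at $\delta_V$, and $\cL$ extends to a local system near $\delta_V$.
\end{lem}

\begin{proof}
Put $F_0=E(V)$ and $C_0=F_0\cap C$. The extension $F_0/C_0$ is regular, so $R_0=F_0\otimes_{C_0}F_0$ is a regular noetherian domain. Its spectrum is a localisation of $Z$ containing $\delta_V$. This proves the first assertion.

By the Zariski--Nagata purity theorem, the ramification locus of $\cL$ in $\Spec\,R_0$ is a divisor. The ring $F\otimes_CF$ is ind-\'etale over $R_0$. So the inverse image $\Delta$ of this divisor in $\Spec(F\otimes_CF)$ is the ramification locus of the pull-back of $\cL$. Hence $\si^k(\Delta)=\Delta$.

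Suppose that $\delta\in\Delta$. The generic points of $\Delta$ contained in $\delta$ form a finite non-empty set, which $\si^k$ permutes. Replace $k$ by a multiple, so that one of them, say $z'$, is fixed. By \ref{periodic}, $z'=z_{C'}$, where $C'\supset C$ is $\si^k$-stable and $\trdeg(C'/C)=1$. Choose $c\in C'\setminus C$, and let $F_1$ be the perfect hull of $F_0C(c)$.

The set $\Delta$ is the inverse image of a divisor in $\Spec(F_1\otimes_CF)$. Let $e$ be the number of components of that divisor. The set $\Delta$ is also an inverse image from $\Spec(F\otimes_CF_1)$, so it is stable under $1\otimes\Gal(F/F_1)$. Since it is stable under $\si^k$, it is stable under $1\otimes g$ whenever $g\in\Gal(F/\si^jF_1)$ and $j\in k\Z$.

For such a $g$, the prime $(1\otimes g)z'$ is a generic point of $\Delta$ containing $c\otimes1-1\otimes g(c)$. Its image in $\Spec(F_1\otimes_CF)$ therefore determines $g(c)$. So $c$ has at most $e$ conjugates over $\si^jF_1$. Equivalently,
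$$[F_1(\si^{-j}c):F_1]\leq e\qquad\hbox{for all }j\in k\Z.$$
The field $C_1=C'\cap F_1$ is relatively algebraically closed in $F_1$, and $\si^{-j}c\in C'$ is algebraic over it. Thus $[C_1(\si^{-j}c):C_1]\leq e$. Moreover $C_1$ is finite over the perfect hull of $C(c)$. So the degrees $[C(c,\si^{-j}c):C(c)]_s$, $j\in k\Z$, are bounded. This contradicts (M2), applied in $\Omega[k]$ over $C$.
\end{proof}

\begin{prop}\label{dimension}
Let $K,F$ be algebraically closed difference fields, independent over $E$, with $F$ modular over $E$. Let $L$ be a finite $\si$-stable Galois extension of $KF$, defined over an algebraically closed subfield of $K$ of transcendence degree $n$ over $E$. Then every irreducible representation $\rho$ of $\Gal(L/KF)$ is defined over an algebraically closed subfield $C$ of $F$ with $\trdeg(C/E)\leq n$.
\end{prop}

\begin{proof}
We apply \ref{construction} with $\dim U=n$.

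\step1 {\em Near $\delta_V$, the sheaf $Q_V$ is a sum of local systems on smooth supports.}

Some power $\si^k$ acts trivially on $\Gal(L/KF)$, and so fixes $\rho$. It carries one set of choices in \ref{construction} to another. By \ref{canonical}, it preserves the finite family $(z,\cL_z)_{z\in\cZ}$. Increasing $k$, we may assume that it fixes each $z\in\cZ$ and the class of each $\cL_z$. By \ref{periodic}, each $z\in\cZ$ is of the form $z_C$.

Take $V$ large enough for \ref{canonical}, and for \ref{smooth} to apply to each $z\in\cZ$. Every constituent of $Q_V$ passing through $\delta_V$ is then the intermediate extension of a local system which extends across $\delta_V$, on a support $Z$ which is smooth at $\delta_V$. Near $\delta_V$ it is therefore a local system on $Z$, placed in degree $-\dim Z$.

\step2 {\em One of these supports has dimension at least $2m-n$.}

Choose $T$ affine, and let $j$ be the integer determined by $t$. By (W4), $j\geq n+2m$. The complex $Q_V[-j]$ has a non-zero stalk at $\delta$ in degree $2n$, because it carries $\bar t$. By Step 1, some constituent has a support $Z$ with $j-\dim Z=2n$. Hence
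$$\dim Z=j-2n\geq2m-n.$$
Let $z=z_C$ be the corresponding prime. Then $\trdeg(C/E)=2m-\dim Z\leq n$.

\step3 {\em The representation $\rho$ is defined over $C$.}

Let $\tilde F=\kappa(z)^{alg}$. By \ref{symbol}(3), $H^{2n}_c(T_{\tilde F},\cH)\neq0$, where $T_{\tilde F}$ is the geometric fibre of $T$ over $z$. By Poincar\'e duality, there is a non-zero morphism between the two pull-backs of $\cF$ to this fibre.

These pull-backs give two representations of $\Pi(\tilde F)$, one for each copy of $F$ in $\tilde F$. Both are irreducible, since $\Pi(\tilde F)\to\Pi(F)$ is onto. They are therefore isomorphic. Their common kernel corresponds to a Galois extension defined over each of the two copies of $F$, and these copies are independent over $C$. By \ref{descent}, it is defined over $C$.
\end{proof}

\section{The main results}

\begin{thm}\label{bilinear}
Let $K,F$ be algebraically closed difference fields, independent over $E$, with $F$ modular over $E$. Let $L$ be a finite $\si$-stable Galois extension of $KF$.
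\begin{enumerate}
\item $\Gal(L/KF)$ is an abelian $p$-group, and $L$ is unramified over $\Spec(K\otimes_EF)$.
\item Every character $\Gal(L/KF)\to\Z/p^r$ has the form $[a,b]$, where $a\in U(K)$ and $b\in U(F)$ are additive over $E$, and $U$ is a product of Witt groups.
\end{enumerate}
As $L$ varies, the characters obtained in (2) are exactly the $\si$-periodic elements of $M(K)\otimes_DM(F)$.
\end{thm}

\begin{proof}
Let $\Gamma=\Gal(L/KF)$, and let $\rho$ be an irreducible representation of $\Gamma$. Choose $n$ as in \ref{dimension}. Let $F_0,\dots,F_n$ be independent realisations of $tp(F/K)$, and let $F'$ be the algebraic closure of their compositum. It is modular over $E$ and independent from $K$.

Let $L_i$ and $\rho_i$ be the copies of $L$ and $\rho$ over $KF_i$, and let $L'=L_0\cdots L_nF'$. By \ref{descent}, each $L_iF'$ meets the compositum of the others only in $KF'$. So $\Gal(L'/KF')=\Gamma^{n+1}$, and $\rho'=\rho_0\otimes\dots\otimes\rho_n$ is irreducible.

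The extension $L'$ is $\si$-stable, and is defined over the same subfield of $K$ as $L$. By \ref{dimension}, $\rho'$ is defined over some $C\subseteq F'$ with $\trdeg(C/E)\leq n$. Since the $n+1$ fields $F_i$ are independent, one of them is independent from $C$ over $E$. Say it is $F_0$.

\step1 {\em $\Gamma$ is abelian.}

The representation $\rho_0\otimes\rho_0^\vee$ is a summand of $\rho'\otimes\rho'^\vee$. So it is defined over both $C$ and $F_0$, and is trivial by \ref{descent}. Hence $\rho$ has dimension $1$. This holds for every irreducible $\rho$.

\step2 {\em $L$ is unramified.}

Let $\mathfrak p$ be a prime of $K\otimes F_0$. It generates a prime $\mathfrak q$ of $K\otimes F'$. In the residue field of $\mathfrak q$, the fields $KF_0$ and $F'$ are independent over $F_0$. So any subfield of $F'$ independent from $F_0$ over $E$ remains independent from $K$ there. Thus $\mathfrak q$ lies over the generic points of $\Spec(K\otimes C)$ and of $\Spec(K\otimes F_i)$ for $i\geq1$.

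It follows that the characters $\rho',\rho_1,\dots,\rho_n$ are unramified at $\mathfrak q$. Hence so is $\rho_0$. The map $\Spec(K\otimes F')\to\Spec(K\otimes F_0)$ is a limit of smooth surjections, so $\rho_0$ is unramified at $\mathfrak p$.

\step3 {\em Conclusion.}

For $N$ prime to $p$, the K\"unneth formula \cite[Th.\ finitude, 1.11]{SGA} gives
$$H^1(X\times Y,\Z/N)=H^1(X,\Z/N)\oplus H^1(Y,\Z/N)$$
for varieties $X,Y$ over $E$. Passing to the limit, $H^1(\Spec(K\otimes F),\Z/N)=0$. So $\Gamma$ is a $p$-group.

The characters of $\Gamma$ are finite in number and are permuted by $\si$. Hence (2) follows from \ref{tensor}. Conversely, a $\si$-periodic class defines a $\si^k$-stable extension, which lies in a finite $\si$-stable one by \ref{babbitt}.
\end{proof}

\begin{thm}\label{covers}
Let $B$ and $\bG$ be as in \ref{groups}, with $B$ modular. Every finite $\si$-stable Galois extension $L$ of $E(\bG)$ is the function field of a quadratic cover $P\to\bG'\to\bG$, with $E(\bG')$ $\si$-stable. If $B$ lies in a semi-abelian variety, then $P=\bG'$.
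\end{thm}

\begin{proof}
Let $\Gamma=\Gal(L/E(\bG))$. Choose $G=B_{(m)}$ with $m$ so large that $\bG\to G$ is pro-\'etale, and $L$ descends to a Galois extension of $E(G)$ with group $\Gamma$. We first work on $G$, and let $P$ denote the normalisation of $G$ in that extension.

Let $a_1,a_2$ be independent generics of $B$, with images $x,y$ in $G$. Put $K=\acl(Ea_1)$ and $F=\acl(Ea_2)$. These are the algebraic closures of $E(x)$ and $E(y)$, and both are modular. The sum $a_1+a_2$ is a generic of $B$. So $L$ has a copy $L'$ over the perfect hull of $E(a_1+a_2)_\si$, and $L'KF$ is a finite $\si$-stable extension of $KF$. It is obtained by pulling $P$ back along the addition map $\mu:G\times G\to G$.

\step1 {\em $P\to G$ is \'etale.}

Suppose that $P$ is ramified along a divisor $Y$. As $\mu$ is smooth, $\mu^*P$ is ramified along $\mu^{-1}(Y)$. This divisor dominates both factors, so it meets the image of the pro-\'etale map $\Spec(K\otimes F)\to G\times G$. This contradicts \ref{bilinear}(1). By purity, $P$ is \'etale. Let $h:\pi_1(G)\to\Gamma$ be its monodromy.

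\step2 {\em The isogeny.}

Let $J\subseteq\pi_1(G\times G)$ be as in \ref{kernel}, and put $N=h(\mu_*J)$. Since $\mu_*$ is onto, $N$ is normal in $\Gamma$. By \ref{kernel}, $N=\Gal(L'KF/KF)$. So $N$ is an abelian $p$-group, and its fixed field $L'\cap KF$ is $\si$-stable.

Modulo $N$, the homomorphism $h\mu_*$ factors through $\pi_1(G)\times\pi_1(G)$. Restricting to the two axes shows that it equals $h$ on each factor. Hence $\Gamma/N$ is abelian, and the class of $G'=P/N$ is killed by $\partial$. So $G'\to G$ is an isogeny.

\step3 {\em The class of the $N$-torsor $P\to G'$ is quadratic.}

It suffices to treat its image $\chi$ under a homomorphism $N\to\Z/p^r$. Lift $x,y$ to $x'\in G'(K)$ and $y'\in G'(F)$. Then $\chi(x'+y')$ is a character of $\Gal(L'KF/KF)$. By \ref{bilinear}(2), it equals $[u,v]$ for some additive $u\in U(K)$ and $v\in U(F)$.

By \ref{coset}, the loci of $(x,u)$ and of $(y,v)$ over $E$ are cosets of connected subgroups of $G\times U$. These subgroups project isogenously onto $G$. Take an isogeny $G''\to G'$ dominating both of them, and lift $x',y'$ to $x'',y''\in G''$. There are then homomorphisms $f,g:G''\to U$ such that $u-f(x'')$ and $v-g(y'')$ lie in $U(E)$. Constants do not affect the class $[u,v]$ over $KF$.

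Now let $x,y$ denote the coordinates on $G''\times G''$. We have shown that the class $\chi(x+y)-[f(x),g(y)]$ vanishes over $KF$. By \ref{kernel}, it is a sum of classes pulled back from the two factors. Restricting to the axes, we find that both of these classes are $\chi$. Thus
$$\partial\chi(x,y)=[f(x),g(y)]\qquad\hbox{on }G''\times G'',$$
and the right side is bi-additive.

Consequently the class
$$\theta=\partial\chi(x_1+x_2,y)-\partial\chi(x_1,y)-\partial\chi(x_2,y)\in H^1(G'^3,\Z/p^r)$$
vanishes on $G''^3$. It is therefore a character of the deck group of $G''^3\to G'^3$, and so a sum of classes from the three factors. It vanishes on each axis, so $\theta=0$. Pulling $P\to G'\to G$ back to $\bG$ gives the first assertion.

If $G$ is semi-abelian, then so is $G''$, and $f=g=0$. All characters of $N$ are then trivial, so $N=0$.
\end{proof}

\begin{thm}\label{qe}
Let $B$ be a definable modular subgroup of a commutative algebraic group. Then every definable subset of $B^n$ is a finite Boolean combination of quadrics.
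\end{thm}

\begin{proof}
As $B^n$ is modular, we may take $n=1$. Let $E$ be a small elementary substructure containing all the parameters. The $\si$-closure of $B$ is a finite union of translates of $B$, so it is modular, and we may assume that $B$ is $\si$-closed. By compactness, it is enough to show that if $a,a'\in B$ lie in the same $E$-definable quadrics, then $tp(a/E)=tp(a'/E)$.

\step1 {\em We may assume that $B$ is irreducible and that $a,a'$ are generic.}

Apply \ref{coset} to the tuples $(a,\si a,\dots,\si^ma)$. It shows that the $\si$-locus of $a$ over $E$ is a coset of an irreducible $\si$-closed subgroup. The same holds for $a'$. As cosets are quadrics, the two loci coincide. Since $E$ is a model, we may translate by an $E$-point of this locus, and then replace $B$ by the subgroup.

\smallskip
Let $L$ be a finite $\si$-stable Galois extension of the perfect hull $E(\bG)$ of $E(a)_\si$. By \ref{babbitt}, we must find an $E$-embedding of difference fields $L\to\Omega$ sending $a$ to $a'$. Let $P\to\bG'\to\bG$ be given by \ref{covers}. Let $N$ be the group of the torsor $P\to\bG'$, and write $L=E(z)$ with $z\in P(\Omega)$ above $a$.

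\step2 {\em Definition of a map $q$.}

The action of $\si$ on $L$ gives an isomorphism $s_P:P\to P^\si$ above $s$, with $\si(z)=s_P(z)$. It induces an isomorphism $s':\bG'\to\bG'^\si$. As $s'$ lifts a homomorphism along isogenies, it is a homomorphism $s'_0$ followed by a translation. So
$$B'=\{x\in\bG'(\Omega)\mid\si(x)=s'(x)\}$$
is a coset of a subgroup, and projects to $B$ with finite fibres.

Both covers are pulled back from some $B_{(m)}$. Hence a point of $\bG'$ or of $P$ lying above $B$ is determined by its image at that finite level. In this way $B'$ is a definable coset in an algebraic group, and the constructions which follow are definable over $E$.

Let $N$ act on $P^\si$ by transport of structure, so that $\si(w+n)=\si(w)+n$. There is an automorphism $\nu$ of $N$ with $s_P(w+n)=s_P(w)+\nu(n)$. For $x\in B'$, choose $w\in P(\Omega)$ above $x$. The points $\si(w)$ and $s_P(w)$ lie in the same fibre of $P^\si\to\bG'^\si$, and we set
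$$q(x)=\si(w)-s_P(w)\in N/(1-\nu)N.$$
This does not depend on $w$. Moreover $q(x)=0$ if and only if some $w$ above $x$ satisfies $\si(w)=s_P(w)$.

\step3 {\em The map $q$ is quadratic.}

On $\bG'^4$, with coordinates $(x,h_1,h_2,h_3)$, let $\Theta$ be the alternating sum of the eight pull-backs of the torsor $P$ along the maps $x+\sum\epsilon_ih_i$. The class of $P$ is quadratic, so $\Theta$ is trivial. Fix a trivialisation $\Theta\simeq\bG'^4\times N$ over $E$.

The map $s_P$ induces an isomorphism $\Theta\to\Theta^\si$ above $(s',s_0',s_0',s_0')$. As $\bG'^4$ is connected, this isomorphism acts on the factor $N$ by $n\mapsto\nu(n)+n_0$ for a constant $n_0$. Hence the alternating sum of $q$ over any cube with vertices in $B'$ is the class of $-n_0$. Taking $h_1=h_2=h_3=0$ shows that this class is zero.

\step4 {\em Conclusion.}

By \ref{image}, the image of $\{q=0\}$ in $B$ is a finite union of $E$-definable quadrics. It contains $a$, and therefore also $a'$. So there is $z'\in P(\Omega)$ above $a'$ with $\si(z')=s_P(z')$. Since $a'$ is generic, $z'$ is a generic point of $P$. The map $z\mapsto z'$ defines the required embedding.
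\end{proof}

\begin{rem}\label{remarks}
(1) Commutativity is no restriction. Let $B$ be an irreducible $\si$-closed modular subgroup of any algebraic group. The quantifier-free definable subsets of $B^2$ are Boolean combinations of cosets \cite[(7.6)]{CHP}. The graph of inversion is closed and irreducible, so it is a subgroup. Hence $B$ and its Zariski closure are commutative. Thus every modular subgroup of an algebraic group has a definable subgroup of finite index to which \ref{qe} applies.

(2) If $B$ lies in a semi-abelian variety, then $N=0$ throughout the proof of \ref{qe}, and only cosets appear. This recovers the description of definable sets and of finite $\si$-stable extensions in \cite[Theorem 4.4]{CH2}, which was not used above.
\end{rem}

We return to arbitrary modular types. The next result says that the type of an independent triple is determined by the types of its pairs, provided algebraic closures are included.

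\begin{prop}\label{unique}
Let $K_1,K_2,F$ be modular over $E$ and independent over $E$, and put $K=\acl(K_1K_2)$. Fix an enumeration of $F$. If $F'$ is independent from $K$ over $E$, and $tp(F'/K_i)=tp(F/K_i)$ for $i=1,2$, then $tp(F'/K)=tp(F/K)$.
\end{prop}

\begin{proof}
\step1 {\em If $a\in U(K)$ is additive over $E$, then $a\in U(K_1)+U(K_2)$.}

Let $(A_i,a_i)_{i\geq1}$ be a Morley sequence in $tp(K_1,a/K_2)$, beginning with $(K_1,a)$. Put $A=\acl(\bigcup_iA_i)$. The $a_i$ are algebraic over $AK_2$, and $K_2$ has finite transcendence degree over $E$. So for some $e$, the point $a_{e+1}$ is algebraic over $A(a_1,\dots,a_e)$.

By \ref{coset}, the locus of $(a_1,\dots,a_e,a_{e+1})$ over $A$ is a coset of a group $H$ defined over $E$. The projection of $H$ to the first $e$ factors has finite kernel. By indiscernibility and independence, the locus of $(a_1,\dots,a_e,a_{e+2})$ over $A$ is a coset of the same group $H$. Subtracting, we get $a_{e+1}-a_{e+2}\in U(A)$.

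This difference is also algebraic over $A_{e+1}A_{e+2}K_2$. By independence it is algebraic over $A_{e+1}A_{e+2}$. By indiscernibility, then, $a=a_2+w$, with $a_2$ algebraic over $A_2K_2$ and $w$ algebraic over $A_2K_1$. The type of $A_2$ over $K$ in the language of fields is finitely satisfiable in $E$. Specialising $A_2$ into $E$ gives $a\in U(K_2)+U(K_1)$.

\step2 {\em Conclusion.}

Let $L$ be a finite $\si$-stable Galois extension of $KF$. By \ref{bilinear} and Step 1, each of its characters is a sum $\chi_1+\chi_2$ with $\chi_i$ defined over $K_i$. This decomposition is unique by \ref{descent}, so the $\chi_i$ are $\si$-periodic. Hence $L\subseteq L_1L_2K$, where $L_i$ is a finite $\si$-stable Galois extension of $K_iF$.

We have $L_iK=L_i\otimes_{K_iF}KF$, and by \ref{descent} the fields $L_1K$ and $L_2K$ are linearly disjoint over $KF$. By hypothesis, the isomorphism $K_iF\to K_iF'$ extends to $L_i$ for each $i$. So the isomorphism $KF\to KF'$ extends to $L_1L_2K$, and \ref{babbitt} applies.
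\end{proof}

\begin{para}{\bf Ternary dividing lines}.
A formula $\varphi(x,y,z)$ has ${\rm IP}_2$ if there are sequences $(b_j)_{j<\omega}$ and $(c_k)_{k<\omega}$ such that every subset of $\omega^2$ is of the form $\{(j,k)\mid\varphi(a,b_j,c_k)\}$ for some $a$. It has the {\em functional order property} ${\rm FOP}_2$ of Terry and Wolf (\cite{TW}, \cite{ACT}) if this holds for the subsets $\{(j,k)\mid k\leq f(j)\}$, where $f:\omega\to\omega$. A structure is {\em $2$-dependent} if no formula has ${\rm IP}_2$. Terry and Wolf relate the absence of ${\rm FOP}_2$ to approximate quadratic structure in $\Fp^n$; Theorem \ref{qe} gives an exact statement of this kind for modular groups.
\end{para}

\begin{thm}\label{fop}
Let $S$ be a definable set, equipped with all the relations on it which are definable in $\Omega$ with parameters. The following are equivalent:
\begin{enumerate}
\item $S$ is modular.
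\item No formula of $S$ has ${\rm FOP}_2$.
\item $S$ is $2$-dependent.
\end{enumerate}
\end{thm}

\begin{proof}
(1) implies (2). Suppose that $\varphi$ has ${\rm FOP}_2$, with $S$ and $\varphi$ defined over a countable $E$. Let $\kappa=\beth_{\omega_1}$. By Ramsey's theorem and compactness, there are sequences $(b_j)_{j<\kappa}$ and $(c_k)_{k<\kappa}$ of tuples from $S$, mutually indiscernible over $E$, and a tuple $a$ from $S$, such that $\varphi(a,b_j,c_k)$ holds exactly when $k\leq j$.

By local character there is a limit ordinal $\alpha<\kappa$ such that $a$ is independent from both sequences over $E'=\acl(E,b_{<\alpha},c_{<\alpha})$. For $j\geq\alpha$, the type of $b_j$ over $E,b_{<\alpha},c_{<\kappa}$ is finitely satisfiable in $b_{<\alpha}$. So $a,b_j,c_k$ are independent over $E'$ whenever $j,k\geq\alpha$.

The $b_j$ with $j\geq\alpha$ all have the same type over $\acl(E',c_{<\kappa})$. Choose enumerations $F_j$ of the fields $\acl(E'b_j)$ with the same property. Since $2^{|\alpha|}<\kappa$, there are $\alpha\leq j<j'$ such that $F_j$ and $F_{j'}$ have the same type over $\acl(E'a)$. They also have the same type over $\acl(E'c_{j'})$. By \ref{unique}, $b_j$ and $b_{j'}$ have the same type over $a,c_{j'}$. But $\varphi(a,b_{j'},c_{j'})$ holds and $\varphi(a,b_j,c_{j'})$ does not.

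That (2) implies (3) is clear.

(3) implies (1). Suppose that $S$ is not modular. By (M1), some type realised in $S$ is non-orthogonal to a fixed field $k$, which we may take to be pseudofinite of SU-rank $1$ \cite[(7.1)]{CHP}. So there are $A=\acl(A)$, $a\in S$ and $c\in k$ with $c\in\acl(Aa)\setminus A$. Taking a symmetric function of the conjugates of $c$ over $Aa$, we obtain a definable function from a subset of $S$ onto an infinite set $Y\subseteq k$.

For $t\in k$, the map $(y,y')\mapsto y+ty'$ cannot be injective on $Y^2$, which has rank $2$. So every $t\in k$ is a quotient of differences of elements of $Y$, and $k$ is a definable image of a subset of $S^4$. Pseudofinite fields have ${\rm IP}_2$ (\cite{Be}, \cite{He}), and hence so does $S$.
\end{proof}

\begin{para}{\bf Algebraic dynamics}.
An algebraic dynamics over an algebraically closed field $E$ is a variety together with a dominant rational self-map. We let $\si$ act trivially on $E$. The next statement extends \cite[4.8]{CH2} from semi-abelian varieties to all connected commutative groups.
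\end{para}

\begin{prop}\label{dyn}
Let $\phi$ be a dominant endomorphism of a connected commutative algebraic group $G$ over $E$. Assume that $B=\{x\in G(\Omega)\mid\si(x)=\phi(x)\}$ is modular. Let $f:(W,\psi)\to(G,\phi)$ be a dominant, generically finite, separable equivariant map. Then the normalisation of $G$ in $E(W)$ is \'etale over $G$, and is dominated by a quadratic cover of $G$.
\end{prop}

\begin{proof}
Choose a generic point $b$ of $W$ with $\si(b)=\psi(b)$, and let $a=f(b)$. This is a generic of $B$. The fields $E(a)_\si$ and $E(b)_\si$ are the increasing unions of the fields $E(\si^{-j}a)$ and $E(\si^{-j}b)$. The degree $[E(\si^{-j}b):E(\si^{-j}a)]$ does not depend on $j$. So $E(b)_\si$ is a finite $\si$-stable extension of $E(a)_\si$.

Apply \ref{covers} to its Galois closure. For large $m$, the field $E(W)$ is contained in the function field of a quadratic cover of $B_{(m)}$. The projection $B_{(m)}\to G$ is an isogeny, so this is also a quadratic cover of $G$.
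\end{proof}

\begin{para}{\bf Problem}.
Theorem \ref{bilinear} describes the covers which relate a modular type to an independent set, and Theorem \ref{covers} describes all the covers of a modular group. Neither classifies the finite $\si$-stable extensions of the function field of a single trivial type. Which trivial minimal types have such extensions of unbounded degree?
\end{para}

\end{document}
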